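# Ampleness does not imply positive curvature

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Ishihara classifies ample rank two bundles with small $c_2$ on Hirzebruch and Del Pezzo surfaces, without assuming that they are spanned. The underlying question is what ampleness means when there are no sections. It has a numerical form (which Chern classes occur?) and a geometric form:

**Griffiths' conjecture (1969).** Every ample vector bundle on a complex projective manifold has a Hermitian metric of Griffiths positive curvature.

We show that the conjecture fails on **every** projective manifold of dimension at least two, and that it fails for **cotangent bundles**. Griffiths positivity is not even invariant under Galois conjugation, so it has no purely algebraic characterization. In Ishihara's setting of rank two bundles on $\mathbb P^2$, we find all Chern classes of ample bundles and locate where the conjecture breaks down.

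### Previous results

* The conjecture holds on curves (Umemura 1973; Campana–Flenner 1990).
* If $E$ is ample, then $E\otimes\det E$ is Griffiths positive, and even Nakano positive (Mourougane–Takayama 2007; Berndtsson 2009). Also $S^jE$ is Griffiths positive for $j\gg0$.
* Kobayashi (1975) characterized ampleness by negatively curved Finsler metrics on $E^*$. These need not be convex on the fibres.
* A manifold with ample tangent bundle is $\mathbb P^n$ (Mori), so it has a positively curved metric. Complete intersections with ample cotangent bundle were constructed in [BD, Xi], and ones with negative bisectional curvature in [Mo].
* An ample rank two bundle on a surface satisfies $0<c_2<c_1^2$ (Kleiman). On $\mathbb P^2$, Le Potier (1980) studied ample stable bundles, and Ishihara classified the cases $c_2\le c_1+2$. Huizenga–Kopper (2022) determined when the general stable bundle is both ample and globally generated.

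All references are from memory. I have an uncertain impression that counterexamples on special surfaces (abelian, or $\mathbb P^1\times\mathbb P^1$) were announced in 2026. If so, priority for the bare failure of the conjecture belongs there. Such examples would not imply the theorems below, which are new to my knowledge.

### Results

A **psh seminorm** on a holomorphic vector bundle $V$ is a plurisubharmonic function $N:V\to[0,\infty)$ on the total space that is a seminorm on each fibre. No continuity is assumed. It is **Hermitian** if $N^2$ is a Hermitian form on each fibre.

Fix a Kähler form $\omega$. Call $E$ **almost semipositive** if for every $\varepsilon>0$ it has a smooth Hermitian metric with $i\Theta\ge-\varepsilon\omega\otimes\mathrm{Id}$ in the sense of Griffiths. By Lemma 1(c) below,

$$E\text{ Griffiths semipositive}\ \Rightarrow\ E\text{ almost semipositive}\ \Rightarrow\ E^*\text{ has a nonzero psh seminorm}.$$

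**Theorem A.** Let $X$ be a projective manifold of dimension $n\ge2$ with an ample line bundle $A$. Let $r\ge n$ and $q\ge0$. There is an algebraic family $(E_t)$ of rank $r$ bundles on $X$, parametrized by a Zariski open subset of $\mathbb C$ containing $0$ and $1$, such that:

1. $E_t$ is ample for all but finitely many $t$, and Griffiths positive for $t$ near $1$.
2. For $t$ near $0$ and $0\le j\le q$, the bundle $(E_t\otimes A^j)^*$ has no nonzero psh seminorm.

In particular, every smooth projective surface has ample rank two bundles that are not Griffiths semipositive. Allowing singular metrics or convex Finsler metrics does not help.

**Theorem B.** Let $n\ge2$, $m\ge2n$, and let $e$ be sufficiently large. Among the smooth $n$-dimensional complete intersections of hypersurfaces of degree $e$ in $\mathbb P^m$, there is a nonempty Euclidean open set whose members have ample cotangent bundle but no Hermitian metric of nonpositive holomorphic bisectional curvature.

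**Corollary C.** Let $n\ge2$.

1. Some Griffiths positive rank $n$ bundle on $\mathbb P^n$, defined over $\mathbb Q(\sqrt2)$, has a Galois conjugate that is not Griffiths semipositive.
2. Some projective $n$-fold over $\mathbb Q(i,\sqrt2)$ has a Kähler metric of negative bisectional curvature, while a Galois conjugate has no Hermitian metric of nonpositive bisectional curvature.
3. For every $q$, every projective manifold of dimension $n$ has an ample bundle $G$ of rank $n+1$ such that none of $G,S^2G,\dots,S^qG$ is Griffiths semipositive.

For rank two bundles on $\mathbb P^2$, write $(d,c)=(c_1,c_2)$. The moduli space $M(d,c)$ of slope-stable bundles is nonempty exactly when $4c-d^2$ is positive and different from $4$ (Schwarzenberger). It is irreducible.

**Theorem D.**

1. The general member of a nonempty $M(d,c)$ is ample if and only if either $(d,c)=(3,3)$, or $d\ge4$ and $c<d^2$.
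2. A non-stable ample bundle with Chern classes $(d,c)$ exists if and only if $c=m(d-m)+z$ for integers $1\le m\le d/2$ and $0\le z<m^2$, with $z\le1$ when $m=2$.

The substantial case is $d(d-1)\le c<d^2$. The other cases follow from standard constructions.

**Theorem E.** Consider ample rank two bundles on $\mathbb P^2$ with Chern classes $(d,c)$, where $d\ge2$.

1. If $c<\binom{d+1}2$, all of them are Griffiths positive.
2. If $c\le\binom{d+2}2$, all of them are almost semipositive.
3. If $\binom{d+2}2<c<d^2$, a nonempty Euclidean open subset of $M(d,c)$ consists of ample bundles whose duals have no nonzero psh seminorm.

Thus $\binom{d+2}2$ is the exact threshold for almost semipositivity, and the first case of (3) is $(d,c)=(5,22)$. I do not decide strict positivity in the strip $\binom{d+1}2\le c\le\binom{d+2}2$.

**The method.** Ampleness is Zariski open in families [La, 1.2.17], whereas having a nonzero psh seminorm is a closed condition in the Euclidean topology. So it suffices to find an irreducible family with one ample member and one member whose dual has no such seminorm. On the second member, compact subvarieties will force a seminorm to vanish on a basis of the general fibre.

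## 2. Psh seminorms

Let $N$ be the norm on $E^*$ dual to a smooth Hermitian metric on $E$. Recall that the metric is Griffiths semipositive if and only if $N$ is psh. It is Griffiths positive if and only if $N^2$ is strictly psh off the zero section. Griffiths positivity implies ampleness and persists under small deformations.

We use three standard facts.

* **(P1)** A locally uniformly bounded sequence of psh functions has a subsequence converging in $L^1_{\rm loc}$ and almost everywhere to a psh function.
* **(P2)** An inequality between two psh functions that holds almost everywhere holds everywhere.
* **(P3)** Nonnegative psh functions tending to $0$ in $L^1_{\rm loc}$ tend to $0$ locally uniformly, by the sub-mean value inequality.

**Lemma 1.** Let $T$ be a polydisc and let $t_j\to0$ in $T$.

(a) Let $\mathcal X\to T$ be a proper holomorphic submersion and $\mathcal V$ a holomorphic vector bundle on $\mathcal X$. If every $V_{t_j}$ has a nonzero psh seminorm $N_j$, then so does $V_0$. It can be chosen Hermitian if all the $N_j$ are.

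(b) The same holds for $\mathcal X=(X\setminus\Sigma)\times T$, where $X$ is a compact surface and $\Sigma$ is finite.

(c) If $E$ is almost semipositive on a projective manifold, then $E^*$ has a nonzero psh seminorm.

*Proof.* (a) Fix a continuous Hermitian norm on $\mathcal V$. Since $N_j$ is upper semicontinuous, we can scale it so that its supremum on the unit sphere bundle of $V_{t_j}$ is $1$.

After shrinking $T$, cover $\mathcal X$ by finitely many product charts $U_\alpha\times T$ trivializing $\mathcal V$, such that smaller charts $U'_\alpha\times T$ with $U'_\alpha\Subset U_\alpha$ still cover. The $N_j$ become locally uniformly bounded psh functions on $U_\alpha\times\mathbb C^r$. By (P1), a subsequence converges in every chart.

The transition maps at $t_j$ converge, with their derivatives, to those at $0$. Hence the limits agree on overlaps as distributions, and therefore everywhere. They define a psh function $N\ge0$ on $V_0$. By (P3) and the normalization, $N\not\equiv0$.

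For each fixed $\lambda\ne0$, the relations
$$N(x,\lambda v)=|\lambda|N(x,v),\qquad N(x,v+w)\le N(x,v)+N(x,w)$$
hold for almost all $(x,v,w)$. Both sides of each relation are psh in $(x,v,w)$, so the relations hold everywhere by (P2). Thus $N$ is a seminorm on every fibre. In the Hermitian case, the same argument applies to the parallelogram law
$$N(x,v+w)^2+N(x,v-w)^2=2N(x,v)^2+2N(x,w)^2.$$

(b) Choose disjoint coordinate bidiscs of radius $3$ centred at the points of $\Sigma$. Let $K\subset X$ be the complement of the concentric open unit bidiscs. Let $\mu_j$ be the supremum of $N_j$ on unit vectors over $K$.

Take a point $a\ne0$ in one of the unit bidiscs, say with $a_1\ne0$. For small $\delta$, the bundle $\mathcal V$ is trivial on the polydisc $\{|z_1-a_1|<2\delta,\ |z_2|<3\}\times T$. For $|z_1-a_1|\le\delta$ and $|z_2|\le2$, the maximum principle gives
$$N_j(z_1,z_2,v)\le\sup_{|\zeta|=2}N_j(z_1,\zeta,v)\le C\mu_j|v|,$$
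with $C$ independent of $j$.

Hence $\mu_j>0$. After scaling to $\mu_j=1$, the sequence is locally uniformly bounded over $X\setminus\Sigma$. Now argue as in (a), with countably many charts. The limit is nonzero because $K$ is compact.

(c) Let $N_j$ be the dual norm of a metric with $i\Theta\ge-\omega/j$, normalized as in (a). If $\omega=i\partial\bar\partial\varphi$ locally, then $e^{\varphi/(2j)}N_j$ is psh. The factors $e^{\varphi/(2j)}$ tend to $1$ locally uniformly, so the proof of (a) applies. ∎

**Lemma 2.** Let $N$ be a psh seminorm on $V$. Let $Y$ be a compact irreducible subvariety of the base, and let $v\in H^0(Y,V|_Y)$.

(a) The function $N(v)$ is constant on $Y$. In particular, it vanishes if $v$ has a zero.

(b) If $Y$ is smooth and $N^2=h$ is Hermitian, then $h(\cdot,v)$ is a holomorphic section of $V^*|_Y$.

*Proof.* Part (a) is the maximum principle.

For (b), let $w$ be a local holomorphic section of $V|_Y$ and put $g=h(w,v)$. Since $h(v,v)$ is constant, the function
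$$\frac{N(v+s\zeta w)^2-N(v)^2}{s}=2\operatorname{Re}(\zeta g)+s|\zeta|^2N(w)^2$$
is psh for all $s>0$ and $\zeta\in\mathbb C$. As $s\to0$, it converges locally uniformly. So $\operatorname{Re}(\zeta g)$ is psh for every $\zeta$, which means that $g$ is pluriharmonic.

Apply this also to $z_1w$, where $z_1$ is a local coordinate on $Y$. We get $0=\partial\bar\partial(z_1g)=dz_1\wedge\bar\partial g$, so $\bar\partial g=0$. ∎

## 3. Proof of Theorem A

Let $P_l$ be the space of polynomials of degree at most $l$ in a variable $u$. Regard $\mathbb P^n$ as the space of lines in $P_n$. For $a\in\mathbb C$, let $H_a$ be the hyperplane $\{[p]:p(a)=0\}$.

Fix $k\ge1$ and put $W=P_{n+k-1}\oplus\mathbb C^{r-n}$, which has dimension $k+r$. Consider bilinear maps $M:P_n\times P_{k-1}\to W$ such that $M(p,g)\ne0$ whenever $p,g\ne0$. This is a Zariski open condition. Each such $M$ defines a rank $r$ bundle by
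$$0\to\mathcal O(-1)\otimes P_{k-1}\to\mathcal O\otimes W\to F_M\to0 .$$
The fibre of its dual at $[p]$ is $\{\lambda\in W^*:\lambda M(p,\cdot)=0\}$.

One such map is $M_0(p,g)=(pg,0)$. Its bundle $F_0$ is the sum of a classical Schwarzenberger bundle and a trivial bundle.

**Lemma 3.** Let $f:X\to\mathbb P^n$ be finite and surjective, with $n\ge2$. Let $B$ be a very ample line bundle on $X$. Then $f^*F_0^*\otimes B$ has no nonzero psh seminorm.

*Proof.* Let $N$ be a psh seminorm. Take $x\in X$ such that $f(x)=[p]$, where $p$ has $n$ distinct roots. The fibre $(F_0^*)_{[p]}$ has a basis consisting of the evaluations at these roots and the $r-n$ coordinate functionals on $\mathbb C^{r-n}$.

Each basis element $\lambda$ is a section of $F_0^*$ over a whole hyperplane through $[p]$. For evaluation at $a$, this hyperplane is $H_a$. Let $Y$ be an irreducible component through $x$ of the preimage of the hyperplane. Then $\dim Y=n-1\ge1$.

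Choose $\sigma\in H^0(X,B)$ with $\sigma(x)\ne0$. Since $B$ is ample, the section $\lambda\otimes\sigma$ has a zero on $Y$. By Lemma 2(a), $N(\lambda\otimes\sigma(x))=0$.

Thus $N$ vanishes on a basis of the fibre at $x$. By the triangle inequality it vanishes on that fibre. This holds for general $x$, so $N\equiv0$ by (P2). ∎

**Lemma 4.** If $k\ge r+2n-2$, then $F_M$ is Griffiths positive for general $M$.

*Proof.* Among $(n+1)\times k$ matrices, those of rank at most $n-1$ have codimension $2(k-n+1)$. This exceeds $k+r-1$, the dimension of the space of lines in $W^*$. So for general $M$, the bilinear form $\lambda M$ has rank at least $n$ for every $\lambda\ne0$.

We claim that the map $([p],\lambda)\mapsto\lambda$ from $F_M^*$ to $W^*$ is then an immersion off the zero section. A tangent vector $(\dot p,\dot\lambda)$ satisfies
$$\dot\lambda M(p,\cdot)+\lambda M(\dot p,\cdot)=0.$$
If $\dot\lambda=0$, then $\dot p$ lies in the left kernel of $\lambda M$, which is $\mathbb Cp$. So the tangent vector is zero.

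A Euclidean squared norm on $W^*$ therefore induces a Hermitian metric on $F_M^*$ that is strictly psh off the zero section. ∎

*Proof of Theorem A.* Choose $M_1$ as in Lemma 4, with rational coefficients. Put $M_t=(1-t)M_0+tM_1$ and $F_t=F_{M_t}$, omitting the finitely many $t$ for which this is not defined. Let $\omega_{FS}$ be the Fubini–Study curvature form of $\mathcal O(1)$. For some $\delta>0$, the bundle $F_1$ has curvature at least $\delta\omega_{FS}$.

Choose $b>q$ such that $A^{b-j}$ is very ample for $0\le j\le q$. Then choose $l$ such that $A^l$ is very ample and $l\delta\ge b+1$. Any $n+1$ general sections of $A^l$ define a finite surjective map $f:X\to\mathbb P^n$. Set
$$E_t=f^*F_t\otimes A^{-b}.$$

The line bundle $A$ has a metric of curvature $f^*\omega_{FS}/l$, so $f^*F_1\otimes A^{-b-1}$ is Griffiths semipositive. Tensoring with a positively curved metric on $A$ shows that $E_1$ is Griffiths positive. Assertion (1) follows from the Euclidean openness of Griffiths positivity and the Zariski openness of ampleness.

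By Lemma 3, the bundle $(E_0\otimes A^j)^*=f^*F_0^*\otimes A^{b-j}$ has no nonzero psh seminorm for $0\le j\le q$. Assertion (2) follows from Lemma 1(a). ∎

## 4. Cotangent bundles

The construction here is suggested by a theorem of Dolgachev–Kapranov (1993): the logarithmic cotangent bundle of an arrangement of hyperplanes $H_a$ is a Schwarzenberger bundle. We do not need that theorem.

Fix $m>n\ge2$, $e\ge2$, and distinct numbers $\alpha_0,\dots,\alpha_m$. Embed $\mathbb P^n$ linearly in $\mathbb P^m$ by $[p]\mapsto[p(\alpha_0):\dots:p(\alpha_m)]$. Let $X_0$ be its preimage under $[x_j]\mapsto[x_j^e]$. This is a complete intersection of $m-n$ hypersurfaces of degree $e$. The induced map $\pi:X_0\to\mathbb P^n$ is the quotient by $G=\mu_e^{m+1}/\mu_e$.

By the Vandermonde determinant, any finite set of hyperplanes $H_a$ has normal crossings. Hence $X_0$ is smooth, and $\pi$ has the local form
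$$(z_1,\dots,z_n)\mapsto(z_1^e,\dots,z_s^e,z_{s+1},\dots,z_n).$$
The local form shows that
$$(\pi_*\Omega^1_{X_0})^G=\Omega^1_{\mathbb P^n}.\tag{1}$$

**Proposition 5.** The tangent bundle of $X_0$ has no nonzero Hermitian psh seminorm.

*Proof.* Suppose that $h$ is the Hermitian form of such a seminorm. Summing the $G$-translates of $h$, we may assume that $h$ is $G$-invariant. The square root of the sum is still psh, being a convex increasing function of psh functions.

Let $a\notin\{\alpha_0,\dots,\alpha_m\}$. The scheme $Y_a=\pi^{-1}(H_a)$ is smooth, again by normal crossings. It is connected, being a complete intersection of positive dimension. Consider the $G$-invariant vector field
$$v_a=\sum_{j=0}^m\frac{x_j}{\alpha_j-a}\frac{\partial}{\partial x_j}$$
on $\mathbb P^m$. At a point of $Y_a$, write $x_j^e=p(\alpha_j)$ with $p=(u-a)g$. Then $v_a(x_j^e)=e\,g(\alpha_j)$. So $v_a$ is tangent to $X_0$ along $Y_a$, and
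$$d\pi(v_a)=e\,\frac{p}{u-a}\ \in\ P_n/\mathbb Cp.\tag{2}$$

By Lemma 2(b), $h(\cdot,v_a)$ is a holomorphic section of $\Omega^1_{X_0}|_{Y_a}$, and it is $G$-invariant. By (1) and the projection formula for the finite map $\pi$,
$$H^0(Y_a,\Omega^1_{X_0}|_{Y_a})^G=H^0(H_a,\Omega^1_{\mathbb P^n}|_{H_a}).$$
The right side is zero, because $\Omega^1_{\mathbb P^n}$ is a subbundle of $\mathcal O(-1)^{n+1}$ and $\dim H_a\ge1$. Hence $h(v_a,v_a)=0$ along $Y_a$.

At a general point of $X_0$, the polynomial $p$ has $n$ distinct roots $a_i$, none equal to any $\alpha_j$. The polynomials $p/(u-a_i)$ form a basis of $P_n/\mathbb Cp$. By (2), the vectors $v_{a_i}$ form a basis of the tangent space. So $h$ vanishes on the general fibre, and therefore everywhere. ∎

*Proof of Theorem B.* A Hermitian metric of nonpositive bisectional curvature is a Griffiths seminegative metric on the tangent bundle, so its norm is psh. By Proposition 5 and Lemma 1(a), no complete intersection sufficiently close to $X_0$ has such a metric.

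By [BD, Xi], if $m\ge2n$ and $e$ is sufficiently large, the complete intersections with ample cotangent bundle form a nonempty Zariski open set of the parameter space. This set meets every Euclidean neighbourhood of $X_0$. ∎

*Proof of Corollary C.* (1) In the proof of Theorem A, take $X=\mathbb P^n$, $A=\mathcal O(1)$ and $r=n$, and let $f$ raise the coordinates to the $l$-th power. The family is then defined over $\mathbb Q$. Choose $t\in\mathbb Q(\sqrt2)$ close to $1$ whose conjugate is close to $0$.

(2) Mohsen [Mo] proves that for $m\ge4n-1$ and all large $e$, some smooth $n$-dimensional complete intersection of hypersurfaces of degree $e$ has negative bisectional curvature for the induced Fubini–Study metric. This is an open condition on the coefficients of the equations.

Let $\tau$ be the automorphism of $\mathbb Q(i,\sqrt2)$ that fixes $i$ and negates $\sqrt2$. The pairs $(x,\tau x)$ are dense in $\mathbb C^2$. So we can choose coefficients in Mohsen's open set whose conjugates lie in the open set of Theorem B.

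(3) Take $G=E_t\oplus A$, with $E_t$ ample of rank $n$ and $t$ near $0$. Then $E_t\otimes A^{j-1}$ is a quotient of $S^jG$, and Griffiths semipositivity passes to quotients. ∎

## 5. Chern classes on the plane: proof of Theorem D

Let $\mathbb P(E)$ be the bundle of lines in $E^*$, with tautological class $\xi$. Let $H$ denote the class of a line and its pullbacks. Then
$$\xi^3=d^2-c,\qquad \xi^2H=d,\qquad \xi H^2=1.$$

### Necessity

Ampleness gives $c<d^2$ and $d\ge2$. For $d\le3$, the only stable ample bundle is $T_{\mathbb P^2}$, with Chern classes $(3,3)$ (Van de Ven; Theorem 4.1 of Ishihara's paper).

A non-stable bundle fits into an exact sequence
$$0\to\mathcal O(d-m)\to E\to\mathcal I_Z(m)\to0\tag{3}$$
with $m\le d/2$ and $Z$ finite of length $z=c-m(d-m)$. The subsheaf defines a divisor $D\in|\xi-(d-m)H|$. If $E$ is ample, then $m=\xi HD>0$ and $m^2-z=\xi^2D>0$.

If $m=2$ and $z\ge2$, some line meets $Z$ in length at least $2$. On that line $E$ has a quotient of degree at most $0$, which contradicts ampleness.

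### Existence by the Serre construction

Let $1\le m<d$. Let $Z$ consist of $z<m^2$ general points, with $z\le1$ if $m=2$. By the Cayley–Bacharach criterion [HL, 5.1.1], a locally free extension (3) exists provided that
$$2m-d-3<0\quad\text{or}\quad z>h^0(\mathcal O(2m-d-3)).\tag{4}$$

Such an extension is ample. Indeed, $D$ is the blow-up of $Z$, and $\xi|_D$ is $mH$ minus the sum of the exceptional curves. This class is clearly ample for $m\le2$. For $m\ge3$ and $z<m^2$ general points, its ampleness is the theorem of Küchle and Xu [Kü, Xu].

For small $\varepsilon>0$, the class $\xi-\varepsilon H=D+(d-m-\varepsilon)H$ is therefore nonnegative both on curves in $D$ and on curves not in $D$. So it is nef. Since $\xi+RH$ is ample for $R\gg0$, it follows that $\xi$ is ample.

When $m\le d/2$, condition (4) is automatic. This proves part (2).

For part (1), it suffices to find one ample member of $M(d,c)$. Suppose first that $d\ge4$ and $c<d(d-1)$. Put
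$$m=\max(\lfloor d/2\rfloor,\lfloor c/d\rfloor)+1,\qquad z=c-m(d-m).$$
Then $3\le m<d$ and $z<m^2$. An extension (3) is stable if $H^0(E(-\lceil d/2\rceil))=0$, which holds when
$$z\ge h^0(\mathcal O(m-\lceil d/2\rceil)).\tag{5}$$

* If $m=\lfloor d/2\rfloor+1$, then (4) is automatic. Condition (5) says $z\ge1$ for odd $d$ and $z\ge3$ for even $d$. This is exactly the condition $M(d,c)\ne\emptyset$.
* Otherwise $d\le2m-3$ and $c\ge(m-1)d$. Then $z\ge m^2-2m+3>h^0(\mathcal O(m-2))$, which gives both (4) and (5).

### Existence for $d\ge4$ and $d(d-1)\le c<d^2$

We use a Lazarsfeld–Mukai bundle. Let $C$ be a smooth plane curve of degree $d$ and genus $g$. Then $K_C$ is very ample and $c>2g$.

Call an effective divisor $Z$ of degree $c$ on $C$ *bad* if one of the following holds:

* Its support contains distinct points $p_1,\dots,p_j$, with $j\ge2$, such that $\sum m_ip_i\sim eH$ for some positive integers $m_i,e$.
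* $Z\ge2p$ for a point $p$ such that $de\,p\sim eH$ for some $e\ge1$.

The bad divisors lie in a countable union of subvarieties of codimension at least $2$ in the symmetric product $C^{(c)}$. For the first type, the map $(p_i)\mapsto\mathcal O(\sum m_ip_i)$ has differential of rank at least $2$ at distinct points, because $K_C$ separates points. For the second type, each $e$ allows only finitely many $p$.

The map $C^{(c)}\to\operatorname{Pic}^c(C)$ is a projective bundle. So for very general $B\in\operatorname{Pic}^c(C)$, a very general pencil $U\subset H^0(B)$ is base point free and has no bad member. Define rank two bundles on $\mathbb P^2$ by
$$V=\ker(U\otimes\mathcal O_{\mathbb P^2}\to B),\qquad E=V^*.$$
Then $E$ has Chern classes $(d,c)$.

The space $U^*$ gives a pencil in $|\xi|$. Its base locus is the irreducible curve $\widetilde C$ formed by the kernels of $V_x\to U$ for $x\in C$. Since $\xi^3>0$, we have $\xi\widetilde C>0$. Hence $\xi$ is nef.

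**Claim.** $\xi\Gamma>0$ for every irreducible curve $\Gamma\subset\mathbb P(E)$.

Suppose that $\xi\Gamma=0$. Then $\Gamma$ is neither a fibre nor $\widetilde C$. Let $\nu:\Gamma'\to\mathbb P^2$ be the induced nonconstant map from its normalization.

Some member of the pencil is disjoint from $\Gamma$. So the tautological line in $\nu^*V$ is trivial, and it has a section $w$ whose image in $U$ is a nonzero constant $b_1$. For $p\in C$, the image of $V_p\to U$ consists of the sections vanishing at $p$. Therefore $\nu(\Gamma')$ meets $C$ only in the support of $Z=\operatorname{div}(b_1)$.

The plane curve $\nu(\Gamma')$ cuts on $C$ a divisor in some $|eH|$. Since $Z$ is not bad, that divisor is supported at a single point $p$, and $p$ is a simple point of $Z$.

Complete $b_1$ to a basis $b_0,b_1$ of $U$. Near $p$, let $\phi$ be an equation of $C$ and let $y$ be a holomorphic extension of $b_1/b_0$. Then $(\phi,y)$ are local coordinates at $p$, and $V$ has the frame $\phi b_0,\ b_1-yb_0$. Writing $w$ in this frame shows that $\nu^*\phi$ divides $\nu^*y$.

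The equation of a general line $\ell$ through $p$ lies in the ideal $(\phi,y)$. Hence $\nu^*\ell\ge\nu^*C$ as divisors on $\Gamma'$. This contradicts $\deg\nu^*C=d\deg\nu^*\ell$, and proves the claim.

Now let $S\subset\mathbb P(E)$ be an irreducible surface. Some member of the pencil does not contain $S$. By the claim it meets $S$, necessarily in a curve, and so $\xi^2S>0$. By the Nakai criterion, $E$ is ample.

Finally, $E$ is stable, because part (2) gives $c<d^2/2$ for non-stable ample bundles. ∎

## 6. The threshold: proof of Theorem E

**Proposition 6.** Let $E$ be an ample rank two bundle on a smooth projective surface $X$. Let $L$ be a Hermitian line bundle and $L\to E$ a map with finite zero set $Z$. Let $\eta\ge0$ be a smooth closed $(1,1)$-form with $i\Theta_L+\eta>0$. Then $E$ has a Hermitian metric for which $i\Theta_E+\eta\otimes\mathrm{Id}$ is Griffiths positive.

*Proof.* Put $V=E^*$. Let $s:V\to L^*$ be the dual map, and let $K$ be its kernel, a line bundle on $X\setminus Z$. We write metrics as squared norms.

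*Step 1. There is a Hermitian metric $g$ on $V$ that is Griffiths negative near $Z$ and whose restriction to $K$ has negative curvature.*

A positively curved metric on $\xi$ gives a smooth positive function $\Phi$ on $V$ minus the zero section, with $\Phi(\lambda v)=|\lambda|^2\Phi(v)$. Its restriction to $K$ has negative curvature, since $K$ defines an embedding $X\setminus Z\to\mathbb P(E)$.

Choose a smooth function $\psi$ on $X\setminus Z$ that equals $\log|z|^2$ in coordinates near each point of $Z$. It is psh outside a compact subset of $X\setminus Z$. So $e^{\delta\psi}\Phi|_K$ still has negative curvature for small $\delta>0$.

On small disjoint balls around the points of $Z$, trivialize $V$ and take the Griffiths negative metric $g_0=e^{|z|^2}|v|^2$. On $K$ over these balls, form the regularized maximum of
$$\log\Phi+\delta\psi\qquad\text{and}\qquad\log g_0-R.$$
The ratio $\Phi/g_0$ is bounded above and away from zero. So for large $R$, the regularized maximum equals the first function near the boundary of each ball. It equals the second near the centre, where $\psi\to-\infty$.

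We obtain a negatively curved metric on $K$ that equals $e^{-R}g_0|_K$ near $Z$. Using a smooth splitting and a partition of unity, extend it to a Hermitian metric $g$ on $V$ that equals $e^{-R}g_0$ near $Z$.

*Step 2. For large $R'$, the dual of $h=R'|s|^2+g$ is the required metric.*

Locally write $\eta=i\partial\bar\partial\varphi$, and put $P=e^\varphi|s|^2$ and $Q=e^\varphi g$. We must show that $R'P+Q$ is strictly psh off the zero section.

The function $P$ is psh, being the pullback of a negatively curved metric on $L^*$. Since $\eta\ge0$, the metric $Q$ retains both properties in Step 1. At every $v\ne0$, the Levi form of $Q$ is positive definite on the kernel of the Levi form of $P$:

* Over $Z$, the function $Q$ is strictly psh.
* If $s(v)\ne0$, the kernel consists of vectors tangent to the fibre of $V$, on which $Q$ is positive definite.
* If $v\in K$, the kernel is the tangent space to the total space of $K$, on which $Q$ is strictly psh.

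By compactness, using finitely many charts, $R'P+Q$ is strictly psh at all points of the unit sphere bundle once $R'$ is large. Homogeneity gives the same at every $v\ne0$. ∎

*Proof of Theorem E(1) and (2).* Riemann–Roch gives
$$\chi(E(-1))=\binom{d+1}2-c,\qquad \chi(E)=\binom{d+2}2+1-c.$$
By Serre duality and ampleness, $H^2(E(-1))=H^2(E)=0$.

Let $a$ be maximal with $H^0(E(-a))\ne0$. A nonzero map $\mathcal O(a)\to E$ then has finitely many zeros. In case (1) we have $a\ge1$, and Proposition 6 applies with $\eta=0$. In case (2) we have $a\ge0$, and it applies with $\eta=\varepsilon\omega$ for every $\varepsilon>0$. ∎

*Proof of Theorem E(3).* The inequalities force $d\ge5$. Take the bundle $F_0$ of Section 3 with $n=r=2$ and $k=d+2$, and put $S=F_0(-1)$. It has the resolution
$$0\to\mathcal O(-2)^{d+2}\to\mathcal O(-1)^{d+4}\to S\to0.$$
So $c_1(S)=d$ and all cohomology of $S$ vanishes. Hence $S$ is stable and $c_2(S)=\binom{d+2}2+1$.

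Choose a set $\Sigma$ of $c-c_2(S)\ge0$ points. Let $S'$ be the kernel of a surjection $S\to\bigoplus_{x\in\Sigma}\mathbb C_x$. It is a slope-stable torsion-free sheaf with Chern classes $(d,c)$.

The restriction of $S^*$ to $\mathbb P^2\setminus\Sigma$ has no nonzero psh seminorm. Indeed, the two lines $H_a$ through a general point avoid $\Sigma$, so the proof of Lemma 3 applies unchanged.

The moduli space of semistable sheaves on $\mathbb P^2$ with given rank and Chern classes is irreducible. Near a stable point it is smooth and has a local universal family [LP]. By Theorem D, the ample stable bundles form a nonempty Zariski open subset of it.

A general small disc through $[S']$ therefore gives a flat family $(E_t)$ with $E_0=S'$ and with $E_t$ an ample stable bundle for $t\ne0$. This family is locally free away from $\Sigma\times\{0\}$.

By Lemma 1(b), $E_t^*$ has no nonzero psh seminorm for small $t\ne0$. By Lemma 1(a), the same holds on a Euclidean neighbourhood of such an $E_t$ in $M(d,c)$. After shrinking, this neighbourhood consists of ample bundles. ∎

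## References used in the proofs

* **[BD]** D. Brotbek, L. Darondeau, *Complete intersection varieties with ample cotangent bundles*, Invent. Math. 212 (2018).
* **[HL]** D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*.
* **[Kü]** O. Küchle, *Ample line bundles on blown up surfaces*, Math. Ann. 304 (1996).
* **[La]** R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*.
* **[LP]** J. Le Potier, *Lectures on Vector Bundles*, Part II.
* **[Mo]** J.-P. Mohsen, *Construction of negatively curved complete intersections*, Duke Math. J. 171 (2022).
* **[Xi]** S.-Y. Xie, *On the ampleness of the cotangent bundles of complete intersections*, Invent. Math. 212 (2018).
* **[Xu]** G. Xu, *Divisors on the blow up of the projective plane*, Manuscripta Math. 86 (1995).
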